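# Semiparametric causal inference with Bayesian additive regression trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the posterior distribution of a mean response missing at random, and of an average treatment effect, when the regression function has the prior of Bayesian additive regression trees (BART). No propensity score estimate, sample splitting or posterior correction is used. We show that the validity of this inference is decided by the number of trees. With $\sqrt n$ trees, up to a logarithmic factor, the posterior satisfies an efficient Bernstein–von Mises theorem in every dimension, uniformly over classes of bounded variation or of mixed smoothness. With more trees it is doubly robust: smoothness of either the regression function or the propensity score compensates for roughness of the other. The exponent $1/2$ cannot be lowered over this range of classes. With somewhat fewer than $n^{1/3}$ trees, and hence with any fixed number, the coverage of credible intervals can tend to zero even for linear regression functions.

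## 1. Introduction

To learn the effect of a treatment from observational data, one must adjust for covariates that drive both the assignment and the outcome. A widely used Bayesian recipe, due to Hill [12], is to model the outcome by BART [6], average each posterior draw of the regression function over the covariates, and report the resulting credible interval. The method has done very well in comparative studies [7]. This paper asks whether the interval is a valid confidence interval.

Following Ray and van der Vaart [19], we mainly work with one arm of the study. We observe $n$ independent copies of $X=(Z,R,RY)$, where $Z$ is a covariate and $R\in\{0,1\}$ indicates whether the outcome $Y$ is seen. The variables $R$ and $Y$ are independent given $Z$, and the parameter of interest is $\chi=\mathbb EY$.

There are good reasons for doubt. The posterior ignores the propensity score, and such procedures can be badly biased [10, 21]. Trees are piecewise constant, so the usual contraction rates for forests [15, 23] exploit smoothness only up to order one. In higher dimensions these rates are far slower than the $n^{-1/4}$ that semiparametric arguments usually need. Finally, the partitions are learned from the outcomes, and adaptation of this kind is known to bias functionals [5].

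Existing theory does not settle the question. Ray and van der Vaart [19] prove a Bernstein–von Mises (BvM) theorem for Gaussian process priors when both nuisance functions have Hölder smoothness above $d/2$, where $d$ is the dimension of $Z$. They relax the condition on the propensity score by building an estimate of it into the prior. Later work corrects the posterior itself [2, 27]. The closest result for BART is due to Breunig, Liu and Yu [3], who correct each draw using pilot estimates of both nuisance functions, computed on separate data. For uncorrected tree posteriors, Ročková [22] treats known linear functionals under a fixed design and a self-similarity condition, and Castillo and Ročková [4] treat a single tree. The Gaussian limit of BART for infinitely many trees is studied by Petrillo [17], and by McCartan and Huang [16], who also analyse its reproducing kernel space and its approximation by random tree features. Petrillo notes that no precise scaling of the number of trees with the sample size is known.

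We show that the ordinary BART posterior is valid and efficient once the number of trees $T$ is slightly larger than $\sqrt n$. This holds in every fixed dimension, with the original branching probabilities and leaf variances, and without self-similarity. The regression function and the propensity score may be discontinuous. We also prove converses. Too few trees give coverage tending to zero, and for discontinuous functions the BvM theorem also fails when the trees are so numerous that the prior is effectively Gaussian.

The main difficulty is that the forest is drawn from the posterior and may therefore fit the noise. We handle this in two steps. First, the Rényi divergence between the posterior and the prior of the forest is of order $n/T$, plus the cost of representing the true regression function, up to logarithms. Second, the posterior forest contains enough independently drawn trees to approximate the inverse propensity score, although nothing in the likelihood asks for this.

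Several ingredients are borrowed. Bounded variation is the class used for the highly adaptive lasso [26]. That kernel ridge regression can be efficient without a propensity estimate is shown in [13]. We use hyperbolic cross approximation [8], Maurey's sampling argument [18], and spectral approximation of kernels by random features [1, 24]. The second step above is in the spirit of the comparison of point processes through their conditional intensities [9].

Section 2 describes the model and the prior. Section 3 states the results and Section 4 discusses them. The main proofs are in Section 5, with technical and auxiliary results in Sections 6 and 7.

### 1.1. Notation

The letters $c,C$ denote positive constants that depend only on $d$, the fixed parameters of the prior and the constants in the statements. The letter $L$ stands for a factor $C(\log n)^j$, with $j$ depending only on $d$. All three may change between occurrences, and $n$ is always large.

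A *box* is a product of half-open intervals $[x,y)$ contained in $[0,1)^d$, and $\|\cdot\|_2$ is the Lebesgue $L^2$-norm. We write $\preceq$ for the positive semidefinite order and $\|y\|_{A^{-1}}^2=y^\top A^{-1}y$. An event has *overwhelming probability* if its complement has probability $O(n^{-k})$ for every $k$.

## 2. Model details

The covariate has distribution $F$, with density $f$ on $[0,1)^d$, and
$$P(R=1\mid Z)=1/a(Z),\qquad Y=b(Z)+\sigma\xi,$$
where $\xi$ is standard normal and independent of $(Z,R)$. Thus $\chi=\int b\,dF$. True values carry the subscript $0$, and $X^{(n)}$ is the sample.

**Assumption.** For a fixed $M\ge3$ we have $M^{-1}\le f_0\le M$, $1\le a_0\le M$, $|b_0|\le M$ and $M^{-1}\le\sigma_0\le M$.

The efficient influence function and the efficient variance are
$$\widetilde\chi_0(X)=Ra_0(Z)\bigl(Y-b_0(Z)\bigr)+b_0(Z)-\chi_0,\qquad P_0\widetilde\chi_0^2=\sigma_0^2\int a_0\,dF_0+\operatorname{var}_{F_0}b_0 .$$
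Every efficient estimator agrees to order $o_P(n^{-1/2})$ with $\widehat\chi_n=\chi_0+n^{-1}\sum_i\widetilde\chi_0(X_i)$.

### 2.1. The prior

A random tree is grown from the cell $[0,1)^d$. A cell at depth $\ell$ is split with probability $\pi_\ell\in(0,1)$, where $\pi_\ell\to0$. The default of [6] is $\pi_\ell=0.95(1+\ell)^{-2}$. The splitting variable is uniform on $\{1,\dots,d\}$, and the cut is uniform on the corresponding side of the cell. We write $B\in t$ if $B$ is a leaf of the tree $t$, and $|t|$ for the number of leaves.

The forest $\mathbf t=(t_1,\dots,t_T)$ consists of $T=T_n$ independent trees, and $|\mathbf t|=\sum_j|t_j|$. Given the forest,
$$b=\sum_{j=1}^T\sum_{B\in t_j}\theta_{j,B}1_B,\qquad \theta_{j,B}\overset{iid}\sim N(0,v),\qquad v=\tau^2/T,$$
with $\tau>0$ fixed. Independently, $\sigma^2$ has a fixed inverse gamma distribution.

For $F$ we use the Bayesian bootstrap, one of the options in [19]. A posterior draw of $\chi$ is then $\sum_iW_ib(Z_i)$, where $b$ is drawn from its posterior and $(W_1,\dots,W_n)$ is an independent Dirichlet$(1,\dots,1)$ vector.

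### 2.2. Function classes

The *variation* of a function is
$$V(g)=\inf\Bigl\{\|\mu\|_{TV}: g=\int 1_B\,d\mu(B)\Bigr\},$$
where $\mu$ ranges over signed measures on the set of boxes. This is a version of the Hardy–Krause norm. It is finite for sums of trees and for functions in $C^d([0,1]^d)$. We denote by $\mathcal P_{BV}$ the set of distributions with $V(a_0)\le M$ and $V(b_0)\le M$.

To define mixed smoothness, let $e_0=1$ and $e_k(x)=\sqrt2\cos(\pi kx)$. Give $e_0$ level $0$, and give $e_k$ level $l$ if $2^{l-1}\le k<2^l$. Let $g_{\mathbf l}$ be the projection of $g$ onto the tensor products with levels $\mathbf l=(l_1,\dots,l_d)$, and put $|\mathbf l|=\sum_jl_j$. For $0<s\le1$ set
$$\|g\|_{(s)}=\sup_{\mathbf l}2^{s|\mathbf l|}\|g_{\mathbf l}\|_2 .$$
For $\alpha,\beta\in(0,1]$, we denote by $\mathcal P(\alpha,\beta)$ the set of distributions with $\|a_0\|_{(\alpha)}\le M$ and $\|b_0\|_{(\beta)}\le M$.

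The cosine coefficients of a box are $O(\prod_j(1+k_j)^{-1})$, so
$$\|g\|_{(1/2)}\le CV(g).\tag{2.1}$$
Also $\|g\|_{(s)}\le C\|g\|_{C^{sd}}$. Indeed, smoothing $g$ at bandwidth $h$ leaves an error $O(h^{sd})$ and produces a function with $H^d$-norm $O(h^{sd-d})$. Hence $\|g_{\mathbf l}\|_2\le Ch^{sd}(1+2^{-|\mathbf l|}h^{-d})$, and we take $h^d=2^{-|\mathbf l|}$.

## 3. Results

Let $d_{BL}$ be the bounded Lipschitz distance.

**Definition 1.** The posterior satisfies the *BvM theorem uniformly over* $\mathcal P$ if
$$\sup_{P_0\in\mathcal P}\mathbb E_0\,d_{BL}\Bigl(\mathcal L_\Pi\bigl(\sqrt n(\chi-\widehat\chi_n)\mid X^{(n)}\bigr),\,N(0,P_0\widetilde\chi_0^2)\Bigr)\to0 .$$

Equal-tailed credible intervals then have asymptotically exact coverage, uniformly over $\mathcal P$, and efficient length.

Throughout, $\lambda_n=(\log n)^\kappa$, where $\kappa$ is a sufficiently large constant depending only on $d$.

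### 3.1. Forests with many trees

**Theorem 1.** *The BART posterior satisfies the BvM theorem uniformly over each of the following classes.*

*(a) $\mathcal P_{BV}$, if $\lambda_n\sqrt n\le T\le n/\lambda_n$.*

*(b) $\mathcal P(\alpha,\beta)$ with $\alpha+\beta>1$ and $\beta>1/2$, if $T\ge\lambda_nn^{\max(1/2,\,1-\alpha)}$.*

*(c) $\mathcal P(\alpha,\beta)$ with $\alpha+\beta>1$, if $T\ge n^3$.*

The single choice $T=\lceil\lambda_n\sqrt n\rceil$ covers part (a), and part (b) for all $\alpha\ge1/2$ and $\beta>1/2$. It requires no knowledge of the smoothness.

To compare with earlier conditions, let $a_0\in C^{\alpha'}$ and $b_0\in C^{\beta'}$ with $\alpha',\beta'>0$. This choice of $T$ covers $\alpha',\beta'>d/2$, which is the range obtained in [19] for suitably tuned Gaussian process priors. Part (c) covers
$$\alpha'+\beta'>d,$$
so either function may have arbitrarily low smoothness. The usual condition for first-order doubly robust procedures with rate-optimal nuisance estimates is
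$$\frac{\alpha'}{2\alpha'+d}+\frac{\beta'}{2\beta'+d}>\frac12,\qquad\text{that is,}\qquad\alpha'\beta'>\frac{d^2}4 .$$
This is strictly stronger than $\alpha'+\beta'>d$.

The theorem carries over to the procedure of [12], in which the treatment is an additional covariate of a single forest. Suppose that $(Z,R,Y)$ is always observed, with $Y=b(Z,R)+\sigma\xi$, and put $a^r(z)=1/P(R=r\mid Z=z)$. Grow the trees on $[0,1)^d\times\{0,1\}$, choosing the splitting variable uniformly among those that can still be split.

**Corollary 1.** *Suppose that $(a_0^r,b_0(\cdot,r))$ satisfies the conditions of the same part of Theorem 1 for $r=0,1$. Then the posterior of the average treatment effect $\int\bigl(b(z,1)-b(z,0)\bigr)\,dF(z)$ satisfies the BvM theorem, uniformly. The influence function is the difference of those of the two arms.*

### 3.2. Too few or too many trees

We say that the posterior *misses* on $\mathcal P$ if there are $P_n\in\mathcal P$ such that
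$$\sqrt n\,\chi(P_n)\to\infty,\qquad \Pi\bigl(|\chi|\le\chi(P_n)/2\mid X^{(n)}\bigr)\to1\ \text{ in $P_n$-probability}.$$
Along this sequence every equal-tailed credible interval of fixed level has coverage tending to zero, and the posterior is not $\sqrt n$-consistent.

**Theorem 2.**

*(i) If $T\le n^{1/3}/\lambda_n$, the posterior misses on $\mathcal P_{BV}$ and on every $\mathcal P(\alpha,\beta)$. It does so along a sequence in which $a_0$, $b_0$ and $f_0$ are affine functions of $z_1$.*

*(ii) Let $\alpha\le1/2\le\beta$. If $\alpha+\beta<1$, the posterior misses on $\mathcal P(\alpha,\beta)$ for every choice of $T$. If $\alpha+\beta\ge1$, it misses whenever, for some $\epsilon>0$,*
$$T\le n^{\frac13+\frac1{6(\alpha+\beta)}-\epsilon}.$$

*(iii) If $T\ge n^3$, the BvM theorem fails at a fixed $P_0\in\mathcal P_{BV}$ for which $a_0$ and $b_0$ have a single jump.*

For $\beta>1/2$, part (ii) shows that the boundary $\alpha+\beta=1$ in Theorem 1 cannot be moved by any choice of $T$. Taking $\alpha=1/2$ and letting $\beta\downarrow1/2$ also identifies the critical number of trees.

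**Corollary 2.** *Let $T=\lceil n^\vartheta\rceil$. If $\vartheta>1/2$, the BvM theorem holds uniformly over $\mathcal P(1/2,\beta)$ for every $\beta>1/2$. If $\vartheta<1/2$, the posterior misses on $\mathcal P(1/2,\beta)$ for some $\beta>1/2$.*

## 4. Discussion

Adjustment for confounding needs splits that do little to predict the outcome. When the forest contains $J$ such splits, the marginal likelihood charges a factor of about $\sqrt{TJ/n}$ for another one, while the prior contributes a factor of about $T/J$. These balance at $J=T^3/n$, and Lemma 3 proves the corresponding upper bound. Below $n^{1/3}$ trees no such split survives. The posterior then behaves like a consistent model selector and loses uniform validity, as described in [14]. This is a precise form of the regularization-induced confounding discussed in [10].

Theorem 1(a) cannot be obtained by passing to the Gaussian limit, as Theorem 2(iii) shows. A forest with fewer than $n/\lambda_n$ trees can afford to place many cuts at a jump of $b_0$, and the proof uses this.

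Our results concern the exact posterior, Gaussian errors, continuous cut points and fixed $d$. The power $\kappa$ is not optimized, so the theorems give a scaling for $T$ and no numerical recommendation. For very smooth functions, and for $\mathcal P_{BV}$, we locate the critical exponent only between $1/3$ and $1/2$. We do not expect the power $n^3$ to be sharp. Finally, higher-order estimators [11, 20] are efficient under the weaker Hölder condition $\alpha'+\beta'>d/2$, which Theorem 1 does not reach.

## 5. Proofs of the main results

### 5.1. The posterior given the forest

Let $m=\sum_iR_i$. We identify a function $g$ with the vector of its values at the $m$ complete cases and write $\|g\|$ for the Euclidean norm of that vector. We also put $\|g\|_+^2=\sum_{i=1}^ng(Z_i)^2$. The observed responses form the vector $Y=b_0+\varepsilon\in\mathbb R^m$. The *design* is $(Z_i,R_i)_{i\le n}$. Define
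$$A(t)=v\sum_{B\in t}1_B1_B^\top,\qquad K_{\mathbf t}=\sum_jA(t_j),\qquad\Sigma_{\mathbf t}=\sigma^2I+K_{\mathbf t}.$$
The marginal likelihood $p(\mathbf t,\sigma)$ is the $N(0,\Sigma_{\mathbf t})$ density at $Y$.

Let $\mathbb H_{\mathbf t}$ be the span of the leaf indicators, as functions on $[0,1)^d$. For $\psi\in\mathbb H_{\mathbf t}$, let $\|\psi\|_{\mathbf t}^2$ be the minimum of $v^{-1}\sum\theta_{j,B}^2$ over its representations, and put $\|\psi\|_*^2=\|\psi\|_{\mathbf t}^2+\sigma^{-2}\|\psi\|^2$. For $y\in\mathbb R^m$, let $Sy\in\mathbb H_{\mathbf t}$ minimize $\|\psi\|_{\mathbf t}^2+\sigma^{-2}\|y-\psi\|^2$. The standard ridge identities are
$$\|Sy\|_{\mathbf t}^2+\frac{\|y-Sy\|^2}{\sigma^2}=\|y\|^2_{\Sigma_{\mathbf t}^{-1}},\qquad y-Sy=\sigma^2\Sigma_{\mathbf t}^{-1}y,\qquad\langle Sy,\psi\rangle_*=\frac{y^\top\psi}{\sigma^2}.\tag{5.1}$$
Given $(\mathbf t,\sigma)$ and the data, $b=SY+\zeta$, where $\zeta$ is standard Gaussian in $(\mathbb H_{\mathbf t},\|\cdot\|_*)$. By the Cauchy–Schwarz inequality,
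$$V(\psi)\le(v|\mathbf t|)^{1/2}\|\psi\|_{\mathbf t}.\tag{5.2}$$
We split sums over the whole sample as
$$\sum_{i=1}^ng(Z_i)=a_0^\top g+U(g),\qquad U(g)=\sum_{i=1}^n\bigl(1-R_ia_0(Z_i)\bigr)g(Z_i).\tag{5.3}$$

For $u\subset\{1,\dots,d\}$ and $s\in[0,1)^u$, put
$$\phi_{u,s}(z)=\prod_{j\in u}1\{z_j\ge s_j\},\qquad G_u=\int\phi_{u,s}\phi_{u,s}^\top\,ds,\qquad\Gamma=I+\sum_uG_u,$$
with $G_\emptyset=11^\top$. The *chain* $t_{u,s}$ is the tree that cuts the variables $j\in u$ at $s_j$, in increasing order of $j$, always continuing in the upper cell. Thus $A(t_{u,s})\succeq v\phi_{u,s}\phi_{u,s}^\top$. Under the prior, a tree is a chain of type $u$ with a fixed positive probability, and $s$ is then uniform. The tree without splits is called *trivial*. It has probability $q=1-\pi_0$.

The following lemma is proved in Section 7.

**Lemma 1.** *There is a set $\Omega$ of designs, with probability tending to one, on which the following hold.*

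*(i) $m\ge cn$, and in each variable the covariates are at least $n^{-3}$ away from each other and from $0$ and $1$.*

*(ii) $\|g\|_++\sqrt n\|g\|_2\le L(\|g\|+V(g))$ for every $g$.*

*(iii) $|U(g)|\le Ln^{1/4}(\|g\|+V(g))$ for every $g$.*

*(iv) $\|\phi_{u,s}\|^2_{(I+\gamma G_u)^{-1}}\le L\sqrt{n/\gamma}$ for all $u$, $s$ and $0<\gamma\le1$. Hence $\|1_B\|^2_{\Gamma^{-1}}\le L\sqrt n$ for every box $B$.*

*(v) If $g\in\{a_0,b_0\}$ has $\|g\|_{(s)}\le C$ for a given $s$, then for some function $\tilde g$,*
$$\|g\|_{\Gamma^{-1}}^2+V(\tilde g)^2+\|g-\tilde g\|_+^2+U(g-\tilde g)^2\le Ln^{1-s}.$$

*(vi) Let $w$ be a centred Gaussian vector with covariance $\preceq CI$, indexed by all cases or by the complete cases. With overwhelming probability, $g\mapsto\sum_iw_ig(Z_i)$ satisfies the bound in (iii). With probability tending to one, for every $N$, the projection of $w$ onto the span of any $N$ box indicators has squared norm at most $CN\log n$.*

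### 5.2. Proof of Theorem 1: many trees

It suffices to consider an arbitrary sequence of true distributions in the class. In case (a) we put $\alpha=\beta=1/2$, as (2.1) allows. Write
$$\mathcal E=\|b_0\|^2_{\Sigma_{\mathbf t}^{-1}}.$$
Fix $\sigma\in[\sigma_0/2,2\sigma_0]$, draw the data from $P_0$, and draw the forest from $\Pi_\sigma=\Pi(\cdot\mid X^{(n)},\sigma)$. We call a property *typical* if the probability that $\Omega$ occurs and the property fails is $O(n^{-k})$ for every $k$, uniformly in $\sigma$.

The proof rests on two propositions, which are proved in Section 6. Put
$$\rho=L(n/T+\sqrt T)\ \text{ in case (a)},\qquad\rho=L(n/T+n^{1-\beta})\ \text{ in case (b)},\qquad\rho=L\ \text{ in case (c)},$$
with a large enough factor $L\ge\log^2n$.

**Proposition 1.** *(i) Suppose that a property fails on $\Omega$ with probability at most $2e^{-4\rho}$ when the forest is drawn from the prior, independently of the data. Then it is typical. (ii) In cases (a) and (b), $\mathcal E\le C\rho$ is typical.*

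**Proposition 2.** *Let $T\ge\lambda_n\sqrt n$. Let $\mathcal G$ be the set of forests that have at least $qT/2$ trivial trees and satisfy $(1^\top\Sigma_{\mathbf t}^{-1}Y)^2\le T$. On $\Omega$, for every $Y$ and every $k$,*
$$\Pi_\sigma(\Sigma_{\mathbf t}\succeq\Gamma/L)\ge1-3\Pi_\sigma(\mathcal G^c)-O(n^{-k}).$$

*Proof of Theorem 1.* For $\kappa$ large enough, the conditions on $T$ give
$$L\rho=o(n^{\min(\alpha,1/2)}),\qquad\rho=o(T),\tag{5.4}$$
for each factor $L$ that occurs below.

*Step 1: typical forests.* By Lemma 5(i), the binomial tail bound and Proposition 1(i), typically $|\mathbf t|\le CT$ and at least $qT/2$ trees are trivial. The latter gives $\|1\|_{\Sigma_{\mathbf t}^{-1}}\le C$.

Let $y$ be a vector that may depend on the design, the forest and $\sigma$, but not on $\varepsilon$. By the Gaussian tail bound and Proposition 1(i), typically
$$|y^\top\varepsilon|\le C\sqrt\rho\,\|y\|,\qquad|y^\top\Sigma_{\mathbf t}^{-1}Y|\le\|y\|_{\Sigma_{\mathbf t}^{-1}}\bigl(\sqrt{\mathcal E}+C\sqrt\rho\bigr).\tag{5.5}$$
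The second bound follows from the first, applied to $\Sigma_{\mathbf t}^{-1}y$.

We have $\mathcal E=o(T)$, by Proposition 1(ii) in cases (a) and (b), and because $\mathcal E\le Cn$ in case (c). Taking $y=1$ in (5.5) shows that typically $\mathbf t\in\mathcal G$. Proposition 2 and Lemma 1(v) now give, typically,
$$\|a_0\|^2_{\Sigma_{\mathbf t}^{-1}}\le Ln^{1-\alpha},\qquad\mathcal E\le Ln^{1-\beta}.\tag{5.6}$$

Whenever $|\mathbf t|\le LT$, (5.2) and Lemma 1 give, for all $\psi\in\mathbb H_{\mathbf t}$,
$$\|\psi\|_++\sqrt n\|\psi\|_2\le L\|\psi\|_*,\qquad|U(\psi)|\le Ln^{1/4}\|\psi\|_*,\qquad\mathbb E\|\zeta\|_+^2\le L\sqrt n.\tag{5.7}$$
For the last bound, note that $\mathbb E\|\zeta\|_+^2=\mathbb E\sup_{\|\psi\|_*\le1}(\sum_iw_i\psi(Z_i))^2$ with $w$ standard normal in $\mathbb R^n$. Lemma 1(vi) bounds the supremum with overwhelming probability, and it never exceeds $L\sum_iw_i^2$.

For any function $\tilde b$, (5.1) and (5.2) give
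$$\|Sb_0-\tilde b\|+V(Sb_0-\tilde b)\le C\sqrt{\mathcal E}+\|b_0-\tilde b\|+V(\tilde b).\tag{5.8}$$
With $\tilde b$ from Lemma 1(v), Lemma 1(ii) yields
$$\|Sb_0-b_0\|_+^2\le Ln^{1-\beta}.\tag{5.9}$$

*Step 2: the sample average of $b$.* Since $n\widehat\chi_n=\sum_ib_0(Z_i)+a_0^\top\varepsilon$, (5.1) and (5.3) give
$$\sum_{i=1}^nb(Z_i)-n\widehat\chi_n=-\sigma^2a_0^\top\Sigma_{\mathbf t}^{-1}Y+U(S\varepsilon)+U(Sb_0-b_0)+\bigl[a_0^\top\zeta+U(\zeta)\bigr].\tag{5.10}$$
We show that the first three terms are typically $o(\sqrt n)$.

By (5.5) and (5.6), the first is at most $Ln^{(1-\alpha)/2}(\sqrt{\mathcal E}+\sqrt\rho)$ in absolute value. This is $o(\sqrt n)$ by (5.4) and Proposition 1(ii) in cases (a) and (b), and by $\alpha+\beta>1$ in case (c).

The second term is linear in $\varepsilon$. Since $\|Sy\|_*\le\|y\|/\sigma$, its coefficient vector has norm at most $Ln^{1/4}$ by (5.7). By (5.5) and (5.4), the term is at most $Ln^{1/4}\sqrt\rho=o(\sqrt n)$ in absolute value.

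For the third term, use (5.8) and Lemma 1(iii), with $\tilde b=b_0$ in case (a) and with $\tilde b$ from Lemma 1(v) in case (b). This again gives the bound $Ln^{1/4}\sqrt\rho$. Case (c) is Lemma 2 below.

The term in brackets is conditionally centred normal. By (5.1) and (5.7),
$$\operatorname{var}(a_0^\top\zeta)=\sigma^2\|a_0\|^2-\sigma^4\|a_0\|^2_{\Sigma_{\mathbf t}^{-1}},\qquad\operatorname{var}U(\zeta)\le L\sqrt n.$$
By (5.6), its variance is $\sigma^2\|a_0\|^2+o(n)$.

*Step 3: integrating over $\sigma$ and $F$.* With probability tending to one, $\|Y\|^2\le Cn$. Then $|\partial_\sigma\log p(\mathbf t,\sigma)|\le Cn$ on $[\sigma_0/2,2\sigma_0]$ for every forest, so the posterior density of $\sigma$ is at most $Cn$ on this interval.

The hypothesis of Lemma 4 holds by Lemmas 7 and 1(v), so the posterior of $\sigma$ is consistent. By Fubini's theorem, every typical property therefore has posterior probability tending to one. Since $\|a_0\|^2/n=\int a_0\,dF_0+o_P(1)$, the posterior law of (5.10), divided by $\sqrt n$, is asymptotically $N(0,\sigma_0^2\int a_0\,dF_0)$.

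It remains to add $\sqrt n\sum_i(W_i-1/n)b(Z_i)$. Replacing $b$ by $b_0$ changes this by a centred variable with conditional variance at most $\|b-b_0\|_+^2/n$. Now $b-b_0=(Sb_0-b_0)+S\varepsilon+\zeta$. Lemma 1(vi) and the identity $\|S\varepsilon\|_*^2=\sigma^{-2}\varepsilon^\top S\varepsilon$ give $\|S\varepsilon\|_*\le Ln^{1/4}$. So the variance tends to zero, by (5.7) and (5.9).

Finally, $\sqrt n\sum_i(W_i-1/n)b_0(Z_i)$ is independent of $b$ given the data. Writing the weights as normalized exponential variables, Lindeberg's theorem shows that it is asymptotically $N(0,\operatorname{var}_{F_0}b_0)$. ∎

*Proof of Corollary 1.* We repeat the argument with the following substitutions.

All $n$ cases are complete. A box is now a set $B\times\{0\}$, $B\times\{1\}$ or $B\times\{0,1\}$. The quantities $V(g)$, $\|g\|_+^2$ and $\|g\|_2^2$ are summed over the two sections $g(\cdot,r)$, and the projections $P_J$ of Section 7 act on each section.

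The vector $a_0$ becomes $ra_0^1-(1-r)a_0^0$, and $U$ becomes the difference of the corresponding functionals of the two arms. Then (5.3) holds with $\sum_i(g(Z_i,1)-g(Z_i,0))$ on the left.

A chain first splits on $r$ and continues in one arm. Thus $\Gamma$ is block diagonal, and Lemma 1 follows by applying it to each arm. In the proof of Proposition 2, the two chains with $u=\emptyset$ receive their own stages, before all others. In the proof of Proposition 1, the prescribed trees need one more split.

No other step changes. The limiting variance is $\sigma_0^2\int(a_0^1+a_0^0)\,dF_0+\operatorname{var}_{F_0}\bigl(b_0(\cdot,1)-b_0(\cdot,0)\bigr)$, which is the efficient variance. ∎

### 5.3. Proof of Theorem 2: too few or too many trees

In all three parts we take $\sigma_0=1$ and $f_0$ proportional to $a_0$. The covariates of the complete cases are then uniform. Let $D=|\mathbf t|-T$ be the total number of splits.

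*Proof of (i).* Take $a_0=3/2+z_1$, $f_0=a_0/2$ and $b_0=h(z_1-1/2)/\sqrt n$. Then $\sqrt n\chi_0=h/24$.

For $h=0$, Lemmas 3 and 4 show that the posterior concentrates on $\{D=0,\ |\sigma-1|\le1/\log n\}$. By contiguity the same holds for each fixed $h$. When $D=0$, the function $b$ is a constant, equal to $\chi$. Its conditional posterior is normal, with variance at most $\sigma^2/m$ and with mean at most $|1^\top Y|/m$ in absolute value.

Since $\sqrt n\,1^\top Y/m$ tends in distribution to $N(0,2)$ for every $h$,
$$\lim_{h\to\infty}\limsup_{n\to\infty}\mathbb E_0\Pi\bigl(|\chi|>\chi_0/2\mid X^{(n)}\bigr)=0.$$
Let $h=h_n\to\infty$ slowly enough. ∎

*Proof of (ii).* Put $D_n=\min(\sqrt n,1+T^3/n)$. The assumptions allow us to choose
$$0<\nu_0<\nu_1<\nu_2<\min\Bigl(\frac34,\frac1{2(\alpha+\beta)}\Bigr)\quad\text{with}\quad D_n\le n^{\nu_0}.$$
Let $k$ range over the integers in $[n^{\nu_1},n^{\nu_2}]$, and let the $\omega_k$ be independent standard normal variables. Put $c_k=k^{-\alpha-1/2}$ and $\delta=\min\{(n\log n)^{-1/2},n^{-\nu_2(\beta+1/2)}\}$, and take
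$$b_0=\delta\sum_k\omega_ke_k(z_1),\qquad a_0=2+\sum_kc_k\omega_ke_k(z_1),\qquad f_0=a_0/2.$$

With probability tending to one, the sum of the $\omega_k^2$ over each level $l$ is at most $2^l$. Gaussian tail bounds on a fine grid also give $\|a_0-2\|_\infty\le Ln^{-\alpha\nu_1}$ and $\|b_0\|_\infty\le Ln^{-1/8}$. The distribution then belongs to $\mathcal P(\alpha,\beta)$. For the remaining $\omega$ we redefine $a_0=2$ and $f_0=1$.

The true value is $\chi_0=(1+o_P(1))\theta_n$, where $\theta_n=\frac\delta2\sum_kc_k$. If $\alpha<1/2$, then $\sqrt n\theta_n\ge n^c$. If $\alpha=1/2$, then $\sqrt n\theta_n\asymp\sqrt{\log n}$ and $\nu_0<1/2$. In both cases
$$\sqrt n+Ln^{1/4}\sqrt{D_n}=o(n\theta_n).\tag{5.11}$$
We show that $\chi=o_P(\theta_n)$ under the joint law of $\omega$, the data and a posterior draw. Averaging then gives a deterministic sequence of values of $\omega$ along which the posterior misses.

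Because $f_0/a_0=1/2$, the number and the covariates of the complete cases are independent of $\omega$. Let $E$ be the matrix with columns $e_k\in\mathbb R^m$. By (7.1), $E^\top E\preceq Cn I$ with probability tending to one. Given these covariates, $Y$ is centred normal with covariance $\Xi=I+\delta^2EE^\top\preceq(1+C/\log n)I$. Lemmas 3 and 1(vi) apply to $Y$, since their conclusions involve only the complete cases.

By Lemmas 3 and 4, we may therefore assume that $|\sigma-1|\le1/\log n$, $|\mathbf t|\le LT$ and $D\le L(1+T^3/n)$. The space $\mathbb H_{\mathbf t}$ is spanned by $D+1$ boxes, namely the cube and one child of each split. Put $\hat b=SY$. From $\|\hat b\|_*^2=\sigma^{-2}Y^\top\hat b$ and the two assertions of Lemma 1(vi), we get $\|\hat b\|_*\le L\sqrt{D_n}$. By (5.1) and (5.3),
$$\sum_{i=1}^n\hat b(Z_i)=2\cdot1^\top Y-2\sigma^2\langle1,\hat b\rangle_{\mathbf t}+U(\hat b)+\sum_kc_k\omega_k\,e_k^\top\hat b.$$
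Giving every leaf the value $1/T$ shows that $\|1\|_{\mathbf t}\le L$. Hence the first three terms are $o_P(n\theta_n)$, by (5.7) and (5.11).

The posterior of $(\mathbf t,\sigma)$ depends only on the complete cases. Given these cases and $(\mathbf t,\sigma)$, the vector $\omega$ is therefore normal, with covariance $\preceq I$ and mean $\bar\omega=\delta E^\top\Xi^{-1}Y$. Moreover $\mathbb E\bar\omega_k^2\le2n\delta^2$. Since $\|E^\top\hat b\|\le L\sqrt{nD_n}$, the last term is
$$O_P\Bigl(L\sqrt{nD_n}\,\bigl(\sqrt n\,\delta\,n^{-\alpha\nu_1}+n^{-\nu_1/2}\bigr)\Bigr).$$
This is $o_P(n\theta_n)$, because $\theta_n\ge c\,\delta n^{\nu_1(1/2-\alpha)}$, $\sqrt n\theta_n\to\infty$ and $\nu_0<\nu_1$.

By (5.3) and (5.7), $\sum_i\zeta(Z_i)$ has conditional variance $O(n)$. The bootstrap weights contribute to $\chi$ a centred term with conditional variance at most $\|b\|_+^2/n^2=o_P(1/n)$. Thus $\chi=o_P(\theta_n)$. ∎

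*Proof of (iii).* Let $\mu$ be the expected counting measure of the endpoints of the first sides of the leaves of one prior tree. It is finite, so there is $x\in(0,1)$ with $\mu[x-h,x+h]=O(h)$ as $h\to0$. Take $b_0=1\{z_1\ge x\}$ and $a_0=2+b_0$.

The proof of Theorem 1(c) applies with $\alpha=\beta=1/2$, except for the bound on $a_0^\top\Sigma_{\mathbf t}^{-1}b_0$. Hence the posterior of $\sqrt n(\chi-\widehat\chi_n)$ is asymptotically a mixture of normal laws with the efficient variance and with means $-\sigma^2a_0^\top\Sigma_{\mathbf t}^{-1}b_0/\sqrt n$. Since $a_0^\top\Sigma_{\mathbf t}^{-1}b_0\ge\mathcal E-C\sqrt{\mathcal E}$, it suffices to bound $\mathcal E/\sqrt n$ away from zero in probability.

Let $w(z)=\operatorname{sign}(z_1-x)1\{|z_1-x|<n^{-1/2}\}$. Then $w^\top b_0\asymp\|w\|^2\asymp\sqrt n$ with probability tending to one. For every box, $\mathbb E_0(w^\top1_B)^2\le Cn$. This improves to $C\sqrt n$ if the first side of $B$ has no endpoint within $n^{-1/2}$ of $x$, because then $\int w1_B=0$. By the choice of $x$, the prior mean of $w^\top K_{\mathbf t}w$ is $O_P(\sqrt n)$.

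By Lemma 5(ii) and Proposition 1(i), $w^\top K_{\mathbf t}w$ typically exceeds its prior mean by at most $L\|w\|^4/\sqrt T$. So $w^\top\Sigma_{\mathbf t}w=O_P(\sqrt n)$. The claim follows from $\mathcal E\ge(w^\top b_0)^2/w^\top\Sigma_{\mathbf t}w$. ∎

## 6. Technical results

In this section the design lies in $\Omega$, and $\mathbb E_\Pi$ denotes expectation over the prior of the forest.

### 6.1. The information in the forest

*Proof of Proposition 1.* Put $\bar\Sigma=\mathbb E_\Pi\Sigma_{\mathbf t}$, $\Delta=\Sigma_{\mathbf t}-\bar\Sigma$ and $H=\bar\Sigma^{-1/2}\Delta\bar\Sigma^{-1/2}$. The chains show that $\bar\Sigma\succeq c\Gamma$.

Write $Y=\bar\Sigma r+e$, where
$$(r,e)=(\bar\Sigma^{-1}\varepsilon,\ b_0)\ \text{ in cases (a), (b)},\qquad(r,e)=(\bar\Sigma^{-1}Y,\ 0)\ \text{ in case (c)},$$
and let
$$k=\sup_B\bigl\{\|1_B\|^2_{\Gamma^{-1}}+(r^\top1_B)^2\bigr\}.$$
The variable $1_B^\top\bar\Sigma^{-1}\varepsilon$ is centred normal with variance at most $L\sqrt n$, by Lemma 1(iv). There are at most $(n+1)^{2d}$ distinct vectors $1_B$. Also $(1_B^\top\bar\Sigma^{-1}b_0)^2\le Ln^{3/2}$. So with overwhelming probability, $k\le L\sqrt n$ in cases (a) and (b), and $k\le Ln^{3/2}$ in case (c). Fix such data. Then $Lk/T\le1$, and $Lk^2/T$ is of the order of $\rho$ or smaller.

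*Step 1: the marginal likelihood.* Substituting $Y=\Sigma_{\mathbf t}r+(e-\Delta r)$ gives
$$Y^\top\Sigma_{\mathbf t}^{-1}Y=r^\top\bar\Sigma r+2r^\top e-r^\top\Delta r+\mathcal Q,\qquad\mathcal Q=\|e-\Delta r\|^2_{\Sigma_{\mathbf t}^{-1}}.$$
Hence, as a function of the forest, $p(\mathbf t,\sigma)$ is proportional to
$$\tilde p(\mathbf t)=\exp\tfrac12\bigl\{r^\top\Delta r-\log\det(I+H)-\mathcal Q\bigr\}.$$

The diagonal entries of $K_{\mathbf t}$ equal $\tau^2$, so the eigenvalues of $I+H$ are at least $c/n$. With $\varphi(x)=\sqrt{1+x^2}-1$, we have $0\le x-\log(1+x)\le C\varphi(x)\log n$ whenever $1+x\ge c/n$. Therefore
$$e^{\Phi_0-\mathcal Q/2}\le\tilde p\le e^{\Phi_1-\mathcal Q/2},\qquad\Phi_0=\tfrac12(r^\top\Delta r-\operatorname{tr}H),\qquad\Phi_1=\Phi_0+C\log n\operatorname{tr}\varphi(H).$$

Replacing a tree $t$ by $t'$ changes $r^\top\Delta r$ by at most $Ck(|t|+|t'|)/T$, and changes $H$ by at most this amount in trace norm. The map $H\mapsto\operatorname{tr}\varphi(H)$ is 1-Lipschitz in trace norm, since $|\varphi'|\le1$. Moreover $\mathbb E_\Pi\Phi_0=0$. Since $H$ is a sum of $T$ independent centred matrices, $\mathbb E_\Pi\operatorname{tr}\varphi(H)\le\mathbb E_\Pi\operatorname{tr}H^2\le Ck^2/T$. Lemma 5(ii) gives
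$$\log\mathbb E_\Pi e^{-\Phi_0}\le Lk^2/T,\qquad\log\mathbb E_\Pi e^{2\Phi_1}\le Lk^2/T.\tag{6.1}$$

*Step 2: the normalizing constant.* We construct a set $\mathcal A$ of forests such that $\Pi(\mathcal A)\ge e^{-\rho_0}$ and $\mathcal Q\le\rho_0$ on $\mathcal A$. Here $\rho_0$ has the same form as $\rho$ and exceeds the bounds in (6.1).

We have $\|A(t)r\|_{\Gamma^{-1}}\le vk|t|$. Take any fixed set of at least $T/2$ indices. By Lemma 7 and Chebyshev's inequality, with prior probability at least $1/2$ the trees with these indices ensure both
$$\Sigma_{\mathbf t}\succeq c\Gamma\quad\text{and}\quad\Bigl\|\sum_j\bigl(A(t_j)-\mathbb E_\Pi A(t_j)\bigr)r\Bigr\|^2_{\Gamma^{-1}}\le Ck^2/T,\tag{6.2}$$
where the sum runs over these indices. In cases (b) and (c), use all the indices and let $\mathcal A$ be this event. Then $\mathcal Q\le C\|e\|^2_{\Gamma^{-1}}+Ck^2/T$, which suffices by Lemma 1(v).

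In case (a), let $N=\lceil\sqrt T\rceil$ and let $\psi=\sum_jc_j1_{B_j}$ be the approximation to $b_0$ from Lemma 8. Discard the boxes that contain no complete case. For each $j$, reserve $n_j=\lceil N|c_j|\rceil$ trees. We require each of them to have at most $2d+1$ leaves, one of which contains the same complete cases as $B_j$.

By Lemma 1(i), this can be arranged by placing $2d$ cuts in prescribed intervals of length at least $n^{-3}$. So each requirement has prior probability at least $n^{-C}$. In total $\sum_jn_j\le LN\le T/2$ trees are reserved. Let $\mathcal A$ be the event that these requirements hold and the other trees satisfy (6.2). Then $\Pi(\mathcal A)\ge e^{-LN}$.

Dividing $c_j$ equally among its $n_j$ trees and using (5.1), we get on $\mathcal A$
$$\mathcal E\le\sigma^{-2}\|b_0-\psi\|^2+\sum_j\frac{c_j^2}{vn_j}\le L\Bigl(\frac n{N^2}+\frac TN\Bigr).$$
The reserved trees contribute at most $LNk/T$ to $\|\Delta r\|_{\Gamma^{-1}}$. Thus $\mathcal Q\le L(n/T+\sqrt T)$ on $\mathcal A$, as required.

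By (6.1), $\Pi(\Phi_0<-3\rho_0)\le e^{-2\rho_0}$. It follows that $\mathbb E_\Pi\tilde p\ge e^{-5\rho_0}$.

*Step 3: conclusion.* Take $\rho\ge6\rho_0$. By the Cauchy–Schwarz inequality and (6.1), every set $\mathcal B$ of forests satisfies
$$\Pi_\sigma(\mathcal B)\le e^{\rho}\bigl(\mathbb E_\Pi[e^{-\mathcal Q}1_{\mathcal B}]\bigr)^{1/2}.$$
This also holds when $\mathcal B$ depends on the data. Taking expectations and using Jensen's inequality proves (i). The same display shows that $\mathcal Q\le4\rho$ is typical.

In cases (a) and (b) we have $\Sigma_{\mathbf t}^{-1}\Delta r=r-\Sigma_{\mathbf t}^{-1}\varepsilon$. Expanding $\mathcal Q$ therefore gives
$$\mathcal E\le\mathcal Q+2b_0^\top r-2b_0^\top\Sigma_{\mathbf t}^{-1}\varepsilon.$$
The variable $b_0^\top r$ is centred normal with variance at most $Ln^{1-\beta}$. With overwhelming probability it is at most $Ln^{(1-\beta)/2}\le\rho$; in case (a) this uses $\sqrt T\ge n^{1/4}$. By (i), the last term is typically at most $C\sqrt{\rho\mathcal E}$. Hence $\mathcal E\le C\rho$. ∎

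### 6.2. The posterior forest is rich

*Proof of Proposition 2.*

*Step 1: inserting a chain.* Let $\mathbf t\in\mathcal G$, and obtain $\mathbf t'$ by replacing a trivial tree with the chain $t_{u,s}$. On $\mathcal G$ we have $v1^\top\Sigma_{\mathbf t}^{-1}1\le2/(qT)\le1/2$. Since $\Sigma_{\mathbf t'}\succeq\Sigma_{\mathbf t}-v11^\top$, the Sherman–Morrison formula gives
$$Y^\top\Sigma_{\mathbf t'}^{-1}Y\le Y^\top\Sigma_{\mathbf t}^{-1}Y+2v(1^\top\Sigma_{\mathbf t}^{-1}Y)^2\le Y^\top\Sigma_{\mathbf t}^{-1}Y+2\tau^2.$$

Let $u'$ run through the initial segments of $u$, including $\emptyset$ and $u$. The leaves of the chain are $\phi_{u,s}$ and the differences of consecutive $\phi_{u',s}$. Hence $\Sigma_{\mathbf t'}\preceq\Sigma_{\mathbf t}+4v\sum_{u'}\phi_{u',s}\phi_{u',s}^\top$. By Hadamard's inequality,
$$\frac{p(\mathbf t',\sigma)}{p(\mathbf t,\sigma)}\ge c\prod_{u'\ne\emptyset}\Bigl(1+4v\|\phi_{u',s}\|^2_{\Sigma_{\mathbf t}^{-1}}\Bigr)^{-1/2}.\tag{6.3}$$

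*Step 2: revealing the trees in order.* Under $\Pi_\sigma$, let $\mathcal F_i$ be generated by $t_1,\dots,t_i$, and put
$$\Sigma_i=\sigma^2I+\sum_{j\le i}A(t_j),\qquad h_u(i)=v\sup_s\|\phi_{u,s}\|^2_{\Sigma_i^{-1}}.$$
The numbers $h_u(i)$ decrease in $i$, and $h_u(0)\le n$.

By Doob's inequality, $\Pi_\sigma(\mathcal G\mid\mathcal F_{i-1})\ge1/2$ for all $i$, except on an event of probability at most $2\Pi_\sigma(\mathcal G^c)$. For $i\le qT/4$, a forest in $\mathcal G$ has at least $qT/4$ trivial trees among $t_i,\dots,t_T$. Both the posterior and $\mathcal G$ are invariant under permutations of the trees. Hence
$$\Pi_\sigma(t_i\text{ trivial},\ \mathcal G\mid\mathcal F_{i-1})\ge\tfrac q4\,\Pi_\sigma(\mathcal G\mid\mathcal F_{i-1}).$$

Let $\Lambda\ge1$, and suppose that
$$\Pi_\sigma(\mathcal G\mid\mathcal F_{i-1})\ge\tfrac12,\qquad h_u(i-1)\le\Lambda,\qquad h_{u'}(i-1)\le1\ \text{ for }\emptyset\ne u'\subsetneq u.\tag{6.4}$$
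Since $\Sigma_{\mathbf t}\succeq\Sigma_{i-1}$, the ratio (6.3) is at least $c\Lambda^{-1/2}$. Now integrate over $t_{i+1},\dots,t_T$. We find that the conditional law of $t_i$ given $\mathcal F_{i-1}$ is at least $\eta=c\Lambda^{-1/2}$ times the law of $t_{u,s}$ with $s$ uniform.

We may therefore generate the forest together with independent trials of success probability $\eta$, and independent uniform points $s_i$, in such a way that $t_i=t_{u,s_i}$ whenever trial $i$ succeeds and (6.4) holds.

*Step 3: iteration.* Treat the nonempty sets $u$ in order of increasing size. For each $u$, run one stage for each of $\Lambda=2^{\lceil\log_2n\rceil},\dots,2,1$. Each stage uses a new block of $N\asymp T/\log n$ consecutive indices, all below $qT/4$.

Suppose that (6.4) holds during a stage. Apply Lemma 7 with $w=1/(T\Lambda)$. Then $\gamma=N\eta w\asymp\Lambda^{-3/2}/\log n$, and $w\sqrt{n/\gamma}\le L\sqrt n/T$ is small enough. With overwhelming probability, at the end of the stage $\Sigma_i\succeq c(I+\gamma G_u)$. By Lemma 1(iv),
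$$h_u(i)\le L\,\frac{\sqrt n}T\,\Lambda^{3/4}\le\Lambda/2.$$
So the bounds on the $h_u$ that are required at the next stage hold.

The last stage for $u$ gives $\Sigma_{\mathbf t}\succeq c(I+G_u/\log n)$. On $\mathcal G$ we also have $\Sigma_{\mathbf t}\succeq cG_\emptyset$. Averaging these inequalities completes the proof. ∎

### 6.3. Rough regression functions

**Lemma 2.** *In case (c), typically $|U(Sb_0-b_0)|\le Ln^{1/2-3\beta/8}$.*

*Proof.* We use Step 1 of the proof of Theorem 1, and first bound point evaluations. Let $P_J$ be the Haar projection of Section 7, with $2^J\asymp\sqrt n$. For $\psi\in\mathbb H_{\mathbf t}$,
$$|\psi(z)|\le Ln^{1/4}\|\psi\|_2+\|\psi\|_{\mathbf t}\Bigl(v\sum_j\sum_{B\in t_j}\bigl[(1-P_J)1_B(z)\bigr]^2\Bigr)^{1/2}.$$
By Lemma 6 and Lemma 5(iii) with $\delta=\beta/2$, the expression in large parentheses has prior mean at most $Ln^{-1/2+\beta/4}$. By Lemma 5(ii) and Proposition 1(i), it typically exceeds this mean by at most $L/\sqrt T$, at all the points $Z_i$. With (5.7) we obtain
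$$\max_i|\psi(Z_i)|\le Ln^{-1/4+\beta/8}\|\psi\|_*.\tag{6.5}$$

Put $\bar R_i=1/a_0(Z_i)$. Define $\|\cdot\|_\circ$ and $\bar b$ in the same way as $\|\cdot\|_*$ and $Sb_0$, but give case $i$ the weight $\bar R_i$ in place of $R_i$. They do not depend on the indicators $R_i$. By (5.7), $c\|\cdot\|_*\le\|\cdot\|_\circ\le L\|\cdot\|_*$.

Let $g=b_0-\bar b$. Comparing the minimizer $\bar b$ with $Sb_0$, and using (5.6) and (5.9), gives $\|g\|_+^2\le Ln^{1-\beta}$. Subtracting the two sets of normal equations gives
$$\langle Sb_0-\bar b,\psi\rangle_*=\sigma^{-2}\sum_{i=1}^n(R_i-\bar R_i)g(Z_i)\psi(Z_i),\qquad\psi\in\mathbb H_{\mathbf t}.$$

For a fixed forest and fixed covariates, the right side is a sum of independent centred vectors in the Hilbert space dual to $\|\cdot\|_\circ$. The $i$th has norm at most $C|g(Z_i)|\,\iota$, where $\iota=\max_i\sup_{\|\psi\|_\circ\le1}|\psi(Z_i)|$. By the bounded differences inequality and Proposition 1(i), the sum typically has norm at most $C\sqrt\rho\,\iota\|g\|_+$. In the same way, typically $|U(g)|\le C\sqrt\rho\|g\|_+$.

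By (6.5), $\|Sb_0-\bar b\|_*\le Ln^{1/4-3\beta/8}$. Apply (5.7) to the first term in $U(Sb_0-b_0)=U(Sb_0-\bar b)-U(g)$. ∎

### 6.4. The number of splits and the error variance

**Lemma 3.** *Let $T\ge1$ be arbitrary. Suppose that $Y$ is centred normal with covariance $\preceq(1+C/\log n)I$. Then, in probability and uniformly in $|\sigma-1|\le1/\log n$,*
$$\Pi_\sigma\bigl(D\le L\min(T,1+T^3/n)\bigr)\to1.$$
*If $T\le n^{1/3}/\lambda_n$, then $\Pi_\sigma(D=0)\to1$ in the same sense.*

*Proof.* Put $\gamma=1/\log n$ and $H=K_{\mathbf t}(I+K_{\mathbf t})^{-1}$. Let $\tilde p(\mathbf t,\sigma)$ be $p(\mathbf t,\sigma)$ divided by the $N(0,\sigma^2I)$ density at $Y$. The forest of trivial trees alone gives $\mathbb E_\Pi\tilde p\ge cq^Tn^{-1/2}$.

The range of $K_{\mathbf t}$ is spanned by $D+1$ boxes. By Lemma 1(vi), with probability tending to one, $Y^\top HY\le C(D+1)\log n$ for all forests. On this event, for all $\sigma$ in the given range,
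$$\tilde p(\mathbf t,\sigma)\le e^{C(D+1)}\det(I+K_{\mathbf t})^{-1/2}\exp\Bigl(\frac{1-\gamma}{2(1+C\gamma)}Y^\top HY\Bigr).$$
The expectation of the last two factors over $Y$ is at most
$$\det(I+K_{\mathbf t})^{-1/2}\det\bigl(I-(1-\gamma)H\bigr)^{-1/2}=\det(I+\gamma K_{\mathbf t})^{-1/2}.$$
By Markov's inequality, with probability tending to one,
$$\sup_\sigma\int_{D\ge1}e^D\,d\Pi_\sigma\le L\sqrt n\,q^{-T}\,\mathbb E_\Pi\bigl[1\{D\ge1\}e^{CD}\det(I+\gamma K_{\mathbf t})^{-1/2}\bigr].\tag{6.6}$$
The right side is at most $L\sqrt ne^{CT}$, by Lemma 5(i). This gives $D\le LT$.

For the second bound, suppose that the nontrivial trees are $t_1,\dots,t_J$. Let $s_j$ be the root cut of $t_j$, let $\phi_j$ be the indicator of its upper cell, and put $\phi_0=1$. Both $1$ and $\phi_j$ are sums of leaves of $t_j$. The Cauchy–Schwarz inequality therefore gives
$$\gamma K_{\mathbf t}\succeq\sum_{j=0}^Jw_j\phi_j\phi_j^\top,\qquad w_0=\frac{\gamma\tau^2}{2(1+D)},\qquad w_j=\frac{\gamma v}{2|t_j|}\quad(j\ge1).$$
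Here $\sum_jw_j\le1$. Adding the terms one at a time,
$$\det(I+\gamma K_{\mathbf t})\ge(1+w_0m)\prod_{j=1}^J(1+w_jr_j),\qquad r_j=\min_x\Bigl\{\sum_{i<j}\frac{x_i^2}{w_i}+\Bigl\|\phi_j-\sum_{i<j}x_i\phi_i\Bigr\|^2\Bigr\}.$$

Let $g_j$ be the distance from $s_j$ to $\{0,1,s_1,\dots,s_{j-1}\}$. On the slab of half-width $g_j$ around the cut $s_j$, the earlier $\phi_i$ do not depend on the variable being cut. Hence $\|\phi_j-\sum x_i\phi_i\|_2^2\ge g_j/2$. At the minimizer, $\sum|x_i|\le\sqrt{r_j}$. Lemma 1(ii) now gives $ng_j\le L(1+r_j)$, and so $1+w_jr_j\ge w_jng_j/L$.

The root cuts are independent, uniform, and independent of the sizes $|t_j|$. Given the earlier cuts, $g_j^{-1/2}$ has mean at most $C\sqrt j$. By Lemma 5(i), the right side of (6.6) is therefore at most
$$L\sum_{J\ge1}\binom TJ\Bigl(L\sqrt{TJ/n}\Bigr)^J\le L\sum_{J\ge1}\frac{y^{J/2}}{\sqrt{J!}}\le L(e^{2y}-1)^{1/2},\qquad y=LT^3/n.$$
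Both remaining assertions follow from Markov's inequality. ∎

**Lemma 4.** *Let $T\ge1$ be arbitrary. Suppose that, at $\sigma=\sigma_0$, the forests with $|\mathbf t|\le CT$ and $\mathcal E\le n^{1-c}$ have prior probability at least $1/4$. Then $\Pi(|\sigma-\sigma_0|>1/\log n\mid X^{(n)})\to0$ in probability.*

*Proof.* We may assume that $c<1/2$. Let $p_0$ be the true density of $Y$ given the design, evaluated at $Y$. All statements below hold with probability tending to one.

Suppose that $|\mathbf t|\le CT$, and write each leaf as $P_J1_B+(1-P_J)1_B$ with $2^J\asymp\sqrt n$. By (7.2), $K_{\mathbf t}$ is dominated by a matrix of rank $L\sqrt n$ and trace $Ln$, plus a matrix of trace $L\sqrt n$. So $\log\det(I+K_{\mathbf t}/\sigma_0^2)\le L\sqrt n$.

For $\sigma\ge\sigma_0$ we have $Y^\top\Sigma_{\mathbf t}^{-1}Y\le(\|\varepsilon\|/\sigma_0+\sqrt{\mathcal E})^2$. Integrating over the given forests and over $\sigma\in[\sigma_0,\sigma_0+1/n]$ gives
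$$\int p\,d\Pi\ge p_0e^{-x},\qquad x=Cn^{1-c/2}.$$
Since $\mathbb E_0(p/p_0)=1$, sets of prior mass at most $e^{-2x}$ have vanishing posterior mass. So we may assume that $\sigma\ge1/n$ and $|\mathbf t|\le C(T+x)$. It now suffices to show that $p\le p_0e^{-2x}$ when $|\sigma-\sigma_0|>1/\log n$.

Let $\psi=SY$. If $\|\psi\|_{\mathbf t}^2>n^{5/4}$, then (5.1) gives $p\le n^me^{-n^{5/4}/2}$, which is small enough. Otherwise
$$|\varepsilon^\top\psi|\le L\sqrt x\,\|\psi\|+Ln^{7/8}.$$
This follows from (5.2) and the first assertion of Lemma 1(vi) if $T\ge x$, and from the second assertion if $T<x$.

Since $\|\psi\|\le\|Y\|\le C\sqrt n$, we get $\|Y-\psi\|^2\ge\|\varepsilon\|^2+2\varepsilon^\top(b_0-\psi)\ge ms^2$, where $s^2=\sigma_0^2(1-n^{-c'})$ for some $c'\in(0,1/2)$. Therefore
$$\log\frac p{p_0}\le-\frac m2\Bigl(\frac{s^2}{\sigma^2}-1-\log\frac{s^2}{\sigma^2}\Bigr)+Cn^{1-c'}.$$
For $|\sigma-\sigma_0|>1/\log n$, the right side is at most $-n/L\le-2x$. ∎

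## 7. Auxiliary results

We use the matrix Chernoff inequality [25, Theorem 1.1] in the following form. If the $X_i$ are independent $k\times k$ matrices with $0\preceq X_i\preceq\theta I$ and $\sum_i\mathbb EX_i=I$, then
$$P\Bigl(\tfrac12I\preceq\sum_iX_i\preceq2I\Bigr)\ge1-2ke^{-1/(8\theta)}.\tag{7.1}$$

### 7.1. Random trees

**Lemma 5.** *(i) $\mathbb E_\Pi e^{x|t|}<\infty$ for every $x$.*

*(ii) Suppose that replacing one tree $t$ by $t'$ changes $\Phi(\mathbf t)$ by at most $\theta(|t|+|t'|)$, where $\theta\le1$. Then $\log\mathbb E_\Pi e^{\Phi-\mathbb E_\Pi\Phi}\le CT\theta^2$.*

*(iii) Let $0<\delta\le1/2$ and let $Q=\prod_jQ_j$ be a box. Consider the leaves whose path from the root has, for every $j$ with $|Q_j|<1$, a cut of variable $j$ inside $Q_j$. Their expected number is at most $C_\delta\operatorname{vol}(Q)^{1-\delta}$.*

*Proof.* (i) Choose $\ell$ such that $\bar\pi=\sup_{i\ge\ell}\pi_i$ satisfies $4\bar\pi e^x<1$. A subtree rooted at depth $\ell$ has $j$ splits with probability at most $(4\bar\pi)^j$. There are at most $2^\ell$ such subtrees, and they are independent.

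(ii) The martingale differences obtained by revealing the trees in order are bounded by $\theta(|t_j|+\mathbb E_\Pi|t|)$. Use (i) and the inequality $e^y\le1+y+y^2e^{|y|}$.

(iii) Fix a path of length $\ell$ and its splitting variables, with variable $j$ occurring $\ell_j$ times. The cuts of different variables are then independent. The $i$th cut of variable $j$ is uniform on an interval whose length $\xi$ is a product of $i-1$ independent uniform variables. It falls in $Q_j$ with probability at most
$$\mathbb E\min(1,|Q_j|/\xi)\le|Q_j|^{1-\delta}\,\mathbb E\xi^{\delta-1}=|Q_j|^{1-\delta}\delta^{-(i-1)}.$$
The sum over $i\le\ell_j$ is at most $|Q_j|^{1-\delta}\delta^{-\ell_j}$. Multiply over $j$ and sum over the paths. This gives the constant $\sum_\ell(2/\delta)^\ell\pi_0\cdots\pi_{\ell-1}$, which is finite. ∎

### 7.2. Haar approximation and the design

Let $E_l$ be the operator that averages over dyadic intervals of length $2^{-l}$. Put $Q_0=E_0$, $Q_l=E_l-E_{l-1}$ and
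$$P_J=\sum_{|\mathbf l|\le J}Q_{l_1}\otimes\cdots\otimes Q_{l_d},\qquad2^J\le n.$$
This is the orthogonal projection onto an orthonormal set $\mathcal H_J$ of tensor Haar functions. For every $z$ we have $\sum_{h\in\mathcal H_J}h(z)^2=|\mathcal H_J|\le(J+1)^d2^J$.

**Lemma 6.** *There are at most $L$ partitions of the cube into congruent dyadic boxes of volume at most $2^{d-J}$ with the following property. The function $(1-P_J)1_{[0,x)}(z)$ is a sum of terms, one for each partition. Each term is bounded by one, and vanishes unless $x$ and $z$ lie in the same cell and $0<x_j<1$ for every variable $j$ that the partition divides. The same holds for $1_{[0,x]}$, without the last condition.*

Here a coordinate $x_j=1$ is counted in the last interval.

*Proof.* Group the indices with $|\mathbf l|>J$ by the first coordinate at which the partial sum exceeds $J$. This gives
$$1-P_J=\sum_{j=1}^d\ \sum_{l_1+\dots+l_j=J}Q_{l_1}\otimes\cdots\otimes Q_{l_{j-1}}\otimes(1-E_{l_j})\otimes1\otimes\cdots\otimes1.$$
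Applied to the indicator of an interval $[0,x_i)$ or $[0,x_i]$, each factor is bounded by one. For $l\ge1$, the factor $Q_l$ vanishes outside the dyadic interval of length $2^{1-l}$ that contains $x_i$. The factor $1-E_l$ vanishes outside that of length $2^{-l}$. Both annihilate constants. ∎

*Proof of Lemma 1.* Part (i) follows from the binomial tail bound and a union bound.

By Bernstein's inequality, we may assume that every dyadic box of volume $x$ contains at most $L(1+nx)$ covariates. A box indicator is a signed sum of $2^d$ indicators $1_{[0,x)}$. Lemma 6 therefore gives
$$\|(1-P_J)1_B\|_+^2+n\|(1-P_J)1_B\|_2^2\le Ln2^{-J}.\tag{7.2}$$
By convexity, the same holds for a general $g$, with an extra factor $V(g)^2$.

(ii) Take $2^J\asymp n/(\log n)^{d+2}$, and apply (7.1) to the Gram matrices of $\mathcal H_J$. With overwhelming probability, the norms $\|\cdot\|$, $\|\cdot\|_+$ and $\sqrt n\|\cdot\|_2$ are equivalent on the range of $P_J$, up to constants. By (7.2), each of these norms of $(1-P_J)g$ is at most $LV(g)$.

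(iii) and (vi). Given the covariates, the weights $w_i=1-R_ia_0(Z_i)$ are independent, centred and bounded. For these weights, as for Gaussian ones, $|\sum_iw_ig(Z_i)|\le\|g\|_+\log n$ holds with overwhelming probability, simultaneously for any $n^C$ fixed functions $g$.

Take $2^J\asymp\sqrt n$. Applying this bound to $\mathcal H_J$ gives
$$\Bigl|\sum_iw_iP_Jg(Z_i)\Bigr|\le L\sqrt{n|\mathcal H_J|}\,\|g\|_2,$$
which is of the required order by (ii). The vectors $((1-P_J)1_B(Z_i))_i$ have an $n^{-1}$-net of size $n^C$. Indeed, $(1_B(Z_i))_i$ takes at most $(n+1)^{2d}$ values, and $P_J1_B$ is Lipschitz in the corners of $B$ with constant $n^C$. By (7.2), $|\sum_iw_i(1-P_J)g(Z_i)|\le Ln^{1/4}V(g)$.

The last assertion of (vi) follows from the chi-square tail bound and a union bound over $N$ and at most $(n+1)^{2dN}$ subspaces.

(iv) The cases $u=\emptyset$ and $\gamma<1/n$ are immediate. In general,
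$$\|y\|^2_{(I+\gamma G_u)^{-1}}=\min_h\Bigl\{\gamma^{-1}\int h(s')^2\,ds'+\Bigl\|y-\int h(s')\phi_{u,s'}\,ds'\Bigr\|^2\Bigr\}.\tag{7.3}$$
For $y=\phi_{u,s}$, let $h$ be the kernel of $P_J$ in the variables $u$, with one argument fixed at $s$. Then $\int h^2\le L2^J$. The residual at $z$ equals $(1-P_J)1_{[0,z_u]}(s)$. By Lemma 6, as a function of $z$ it is bounded by a sum of $L$ indicators of dyadic boxes of volume at most $2^{d-J}$. So (7.3) is at most $L(2^J/\gamma+n2^{-J})$. Take $2^J\asymp\sqrt{n\gamma}$. The bound for boxes follows because $1_B$ is a signed sum of at most $2^d$ functions $\phi_{u,s}$.

(v) Let $\tilde g=\sum_{|\mathbf l|\le J}g_{\mathbf l}$ with $2^J\asymp\sqrt n$. Then $n\|g-\tilde g\|_2^2\le Ln^{1-s}$, and Markov's inequality bounds the last two terms. The fundamental theorem of calculus in each variable gives
$$\tilde g=\sum_u\int h_u(x)\phi_{u,x}\,dx,$$
where $h_u$ is the mixed derivative of $\tilde g$ in the variables $u$, with the other variables set to zero.

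In one dimension, $\psi(0)^2+\|\psi'\|_2^2\le C\sum_k(1+k)^2\langle\psi,e_k\rangle^2$. This inequality between quadratic forms passes to tensor products, so
$$\sum_u\int h_u^2\le C\sum_{|\mathbf l|\le J}4^{|\mathbf l|}\|g_{\mathbf l}\|_2^2\le Ln^{1-s}.$$
This bounds $V(\tilde g)^2$. By the analogue of (7.3) for $\Gamma$, it also bounds $\|g\|^2_{\Gamma^{-1}}$. ∎

**Lemma 7.** *Consider $N\ge\log^3n$ independent trials with success probability $\eta$, and independent uniform points $s_i\in[0,1)^u$. Let $w>0$ and $\gamma=N\eta w\le1$, and suppose that $w\sqrt{n/\gamma}\le1/L$ for a large enough $L$. On $\Omega$, with overwhelming probability,*
$$I+w\sum_{i\ \mathrm{successful}}\phi_{u,s_i}\phi_{u,s_i}^\top\succeq\tfrac12(I+\gamma G_u).$$
*In particular, if $T\ge\lambda_n\sqrt n$, any fixed set of at least $T/2$ prior trees ensures $\Sigma_{\mathbf t}\succeq c\Gamma$ with overwhelming probability.*

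*Proof.* Add $I/N$ to the contribution of each trial, and multiply on both sides by $(I+\gamma G_u)^{-1/2}$. The resulting matrices have expectations summing to $I$. By Lemma 1(iv), each has norm at most $2/\log^3n$. Apply (7.1). For the last assertion, take $w=1/T$, let a success be a chain of type $u$, and average over $u$. ∎

**Lemma 8.** *Let $V(g)\le M$ and $N\le n$. On $\Omega$, there is a combination $\psi=\sum_jc_j1_{B_j}$ of at most $LN$ boxes with $\sum_j|c_j|\le L$ and $\|g-\psi\|^2\le Ln/N^2$.*

*Proof.* Write $g=\int1_B\,d\mu$ with $\|\mu\|_{TV}\le2M$. Draw $N$ boxes independently from $|\mu|/\|\mu\|_{TV}$, and form the signed, rescaled average $g_N$ with mean $g$. Take $N/2<2^J\le N$ and put $\psi=g_N+P_J(g-g_N)$. By (7.2),
$$\mathbb E\|g-\psi\|^2=\mathbb E\|(1-P_J)(g-g_N)\|^2\le Ln/N^2,$$
so some draw attains this bound.

Each $Q_{l_1}\otimes\cdots\otimes Q_{l_d}1_B$ is a combination of at most $4^d$ dyadic boxes with sides $2^{-l_j}$, with coefficients bounded by one. There are at most $L2^J$ such boxes with $|\mathbf l|\le J$. This gives the bounds on the number of terms and on $\sum_j|c_j|$. ∎
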